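# The Optimal Constraint Violation in Online Convex Optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study online convex optimization with adversarial constraints in $\mathbb R^d$. For $d\ge2$, all previous algorithms with $O(\sqrt T)$ regret have violation guarantees polynomial in $T$. We give an algorithm with regret $8\sqrt T$ whose violation is negligible in all but $O(d\log T)$ rounds, and we prove matching lower bounds on cumulative violation. In every fixed dimension the optimal cumulative violation is $\Theta_d\big((\log T)^{(d-1)/(d+1)}\big)$, and we determine the whole regret–violation trade-off. For every $d\ge\log\log T$ it is $\Theta\big(\min\{\sqrt d\,\log T,\sqrt{T\log T}\}\big)$, with universal constants. No Slater condition, smoothness or curvature is assumed.

## 1. Introduction

### 1.1 The problem

Let $B$ be the closed Euclidean unit ball of $\mathbb R^d$, and let $X\subseteq B$ be a known nonempty compact convex set. In round $t$ the learner plays $x_t\in X$. An adversary then reveals a convex loss $f_t$ and a convex constraint $g_t$, both with subgradients of norm at most $1$ on $X$. Put
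$$S_t=\{u\in X: g_\tau(u)\le0\text{ for all }\tau\le t\},$$
and assume $S_T\neq\emptyset$. The regret and the cumulative constraint violation are
$$\mathrm{Reg}_T=\max_{u\in S_T}\sum_{t=1}^T\big(f_t(x_t)-f_t(u)\big),\qquad \mathrm{CCV}_T=\sum_{t=1}^T\max\{g_t(x_t),0\}.$$

Several constraints per round are handled by taking their maximum. For radius $D$ and Lipschitz constant $G$, regret and violation scale by $GD$. Throughout, $c,C>0$ denote universal constants and
$$\alpha_d=\frac{d-1}{d+1}.$$

Yu, Neely and Wei [1] obtained $O(\sqrt T)$ regret and violation for i.i.d. constraints under a Slater condition. Their first footnote and the companion paper [2] treat the adversarial model above. They obtain the same rates for the signed sum $\sum_t g_t(x_t)$, under a uniform Slater condition. Some restriction of the comparator, such as $u\in S_T$, is necessary [3].

Without a Slater condition, noise in the constraints forces violation of order at least $\sqrt T$; see [4, 5] for current results. The adversarial model has no such statistical obstruction. Its central question is how much violation a learner must accept in order to have optimal regret.

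### 1.2 Best previous results

| Source | Regret | CCV |
|---|---|---|
| Sinha–Vaze [6] | $O(\sqrt T)$ | $O(\sqrt T\log T)$ |
| Sinha–Vaze [7] | $\tilde O(\sqrt{dT}+T^\beta)$ | $\tilde O(dT^{1-\beta})$ |
| Vaze–Sinha [8], $d=1$ | $O(\sqrt T)$ | $O(1)$ |
| Balasundaram–Mahendran–Vaze [9], $d=2$ | $O(\sqrt T)$ | $O(T^{1/3})$ |
| Sarkar–Sinha [10] | $O(\sqrt T)$ | $O_d(\sqrt T)$ |
| Sarkar–Chakrabartty [11] | $O(\sqrt{Td\log d})$ | $O(\sqrt{Td\log d})$ |

For strongly convex losses, [10, 11] obtain $O_d(\log T)$ regret and violation.

The $\Omega(\sqrt T)$ lower bound of [6] uses dimension $d=T$. In fixed dimension, [12] proves an $\Omega(T^{(d-1)/(2d)})$ lower bound for the particular algorithm of [8]. The best joint dependence on dimension, regret and violation is posed as an open problem in [11].

### 1.3 New results

**Theorem 1.** There is a deterministic algorithm such that, for every $T$ with $S_T\ne\emptyset$ and with $L=\log(T+1)$,
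$$\mathrm{Reg}_T\le8\sqrt T,\qquad \mathrm{CCV}_T\le C\min\Big\{(dL)^{\alpha_d},\ \sqrt d\,L,\ \sqrt{TL}\Big\}.$$
Moreover, $g_t(x_t)\le3/t^2$ in all but $CdL$ of the first $T$ rounds. The algorithm does not know $T$. It observes only $g_t(x_t)$ and one subgradient each of $f_t$ and $g_t$ at $x_t$.

If the losses are $\mu$-strongly convex for a known $\mu\in(0,1]$, a different parameter choice gives $\mathrm{Reg}_T\le(9+2\log T)/\mu$, with the same violation guarantees.

Let $V^*(d,T,R)$ be the infimum of the numbers $V$ such that, for every $X$, some learner guarantees $\mathrm{Reg}_T\le R$ and $\mathrm{CCV}_T\le V$. Regret below order $\sqrt T$ is impossible even without constraints.

**Theorem 2.** Let $8\sqrt T\le R\le T$.

**(a) Fixed dimension.** For every $d\ge1$,
$$c\Big(\log\frac{2T}R\Big)^{\alpha_d}\le V^*(d,T,R)\le C\Big(d\log\frac{2dT}R\Big)^{\alpha_d}.$$

**(b) Growing dimension.** If $R\le T^{0.99}$ and $d\ge\log\log T$, then
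$$c\min\{\sqrt d\log T,\sqrt{T\log T}\}\le V^*(d,T,R)\le C\min\{\sqrt d\log T,\sqrt{T\log T}\}.$$

**(c) Strongly convex losses.** Suppose all losses are $\frac12$-strongly convex. Every learner on $B$ with regret at most $T^{0.99}$ has worst-case violation at least $c(\log T)^{\alpha_d}$. If $\log\log T\le d\le T^{0.9}$, its worst-case violation is at least $c\sqrt d\log T$.

The lower bounds hold for learners that know $T$ and see the entire functions. They also hold in expectation for randomized learners.

Three consequences follow.

- Allowing regret $T^{0.99}$ instead of $8\sqrt T$ does not change the order of the violation.
- For $d\ge2$, bounded violation is incompatible with any sublinear regret.
- The optimal dimension-free violation is $\Theta(\sqrt{T\log T})$, strictly between the upper and lower bounds of [6].

### 1.4 The idea

Let $s_t(u)$ be the regret budget that remains against the comparator $u$. We track the integral of $s_t(u)^{-20d}$, with a Gaussian weight, over the comparators not yet excluded. Finiteness of this integral forces $s_t>0$, which is the regret bound.

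The weights are not log-concave, but they become log-concave when lifted to a cone in $\mathbb R^{d+1}$. We play the point that represents the centroid of the lifted measure. Loss updates then never increase the integral, while each non-negligible violation shrinks it by a constant factor. Since the weights decay only polynomially in $s_t$, the integral can shrink by at most a factor $T^{O(d)}$ in total.

Cutting through a centroid is the classical center-of-gravity method of Levin and Newman. The extra coordinate acts as a learning rate, and averaging over learning rates in this way is familiar from Squint and MetaGrad [13].

## 2. Two properties of a weighted centroid

We use two classical inequalities.

**Brascamp–Lieb** ([14]; see [15] for convex domains). Let $U$ be a $C^2$ function with positive definite Hessian on an open convex set, with $e^{-U}$ integrable. Under the probability density proportional to $e^{-U}$, every smooth square-integrable $Z$ satisfies
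$$\operatorname{Var}Z\le\mathbb E\langle(\nabla^2U)^{-1}\nabla Z,\nabla Z\rangle.$$

**Grünbaum** (log-concave form, [16, Section 5]). If $Z$ is a nonzero linear function of a random vector with a log-concave density, then $\Pr(Z\ge\mathbb EZ)\le1-1/e$.

Set $n=20d$. Call a pair $(K,s)$ *$\rho$-admissible* if

- $K\subseteq2B$ is compact and convex with nonempty interior, and
- $s$ is a quadratic polynomial with Hessian $\rho I$, where $\rho>0$, and $s>0$ on $K$.

Define
$$W(K,s)=\int_Ke^{-d|u|^2}s(u)^{-n}\,du,\qquad y(K,s)=\frac{\int_Ku\,e^{-d|u|^2}s(u)^{-n-1}\,du}{\int_Ke^{-d|u|^2}s(u)^{-n-1}\,du}\in K.$$

**Proposition 3.** Let $(K,s)$ be $\rho$-admissible and let $y=y(K,s)$.

**(A) Losses.** For every $a\in\mathbb R^d$, the function $\tilde s(u)=s(u)+\langle a,u-y\rangle+|a|^2/\rho$ is positive on $K$, and $W(K,\tilde s)\le W(K,s)$.

**(B) Cuts.** Let $0<|b|\le1$, $0\le h\le2$ and $H=\{u:\langle b,y-u\rangle\ge h\}$. Then
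$$W(K\cap H,s)\le e^{-(1+dh^2)/500}\,W(K,s).$$

Both proofs use the following barrier property:
$$\min_Ks=0\quad\Longrightarrow\quad W(K,s)=\infty.\tag{1}$$
Indeed, let $s(u_0)=0$ with $u_0\in K$. On $u_0+r(K-u_0)\subseteq K$ we have $s=O(r)$. Hence $W$ is at least a constant times $r^{d-n}$, which diverges as $r\downarrow0$.

### 2.1 The lift

For an admissible pair, let $(u,\lambda)\in K\times(0,\infty)$ have density proportional to
$$\lambda^{n-1}e^{-\lambda s(u)-d|u|^2}.\tag{2}$$
The integral of (2) is $\Gamma(n)W(K,s)$, and $\mathbb E[\lambda\mid u]=n/s(u)$. Therefore
$$\Pr(u\in H)=\frac{W(K\cap H,s)}{W(K,s)},\qquad\mathbb E[\lambda(u-y)]=0.\tag{3}$$

**Lemma 4.** The vector $z=(\lambda u,\lambda)$ has a log-concave density. If $\ell$ is an affine function with gradient $a$, then $Z=\lambda\ell(u)$ is a linear function of $z$, and
$$\operatorname{Var}Z\le|a|^2\,\mathbb E\frac{\lambda^2}{\rho\lambda+d}+\frac{\mathbb EZ^2}{2d}.\tag{4}$$

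*Proof.* The map $(u,\lambda)\mapsto z$ has Jacobian $\lambda^d$. So on the open convex cone over the interior of $K$, the density of $z$ is proportional to $e^{-U}$, where
$$U=\lambda s(u)+d|u|^2-(n-d-1)\log\lambda.$$

Write an arbitrary direction at $z$ as $\zeta=\lambda(\xi+\tau u,\tau)$, with $\xi\in\mathbb R^d$ and $\tau\in\mathbb R$. The point $z+r\zeta$ has coordinates
$$\lambda(r)=\lambda(1+r\tau),\qquad u(r)=u+\frac{r\xi}{1+r\tau}.$$
At $r=0$, the second derivatives of $\lambda s(u)$, $|u|^2$ and $-\log\lambda$ are respectively
$$\rho\lambda|\xi|^2,\qquad2|\xi|^2-4\tau\langle u,\xi\rangle,\qquad\tau^2.$$
Since $|u|\le2$, we have $4\tau\langle u,\xi\rangle\le|\xi|^2+16\tau^2$. Thus
$$\nabla^2U[\zeta,\zeta]\ge(\rho\lambda+d)|\xi|^2+(n-17d-1)\tau^2\ge(\rho\lambda+d)|\xi|^2+2d\tau^2.$$
In particular, the Hessian is positive definite.

The derivative of $Z$ along $\zeta$ is $\lambda\langle a,\xi\rangle+Z\tau$. By Cauchy–Schwarz,
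$$\langle(\nabla^2U)^{-1}\nabla Z,\nabla Z\rangle=\sup_{\zeta\ne0}\frac{(\lambda\langle a,\xi\rangle+Z\tau)^2}{\nabla^2U[\zeta,\zeta]}\le\frac{\lambda^2|a|^2}{\rho\lambda+d}+\frac{Z^2}{2d}.$$
Brascamp–Lieb now gives (4). ∎

Below we apply Lemma 4 along families of admissible pairs $(K,s_r)$, and write $\mathbb E_r$ for expectation under the corresponding density (2). Differentiation under the integral is valid because $s_r$ is bounded away from zero on $K$, locally uniformly in $r$.

### 2.2 Proof of Proposition 3(A)

For $r\in\mathbb R$, choose $\kappa(r)$ so that
$$s_r(u)=s(u)+r\langle a,u-y\rangle+\kappa(r)$$
is positive on $K$ and $W(K,s_r)=W(K,s)$.

There is exactly one such value. On the half-line of constants $\kappa$ that give positivity, $W$ is smooth with strictly negative derivative. It tends to $0$ as $\kappa\to\infty$. It tends to $\infty$ at the left endpoint, by (1) and monotone convergence. The implicit function theorem shows that $\kappa(r)$ is smooth, and clearly $\kappa(0)=0$.

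Put $Z_r=\lambda(\langle a,u-y\rangle+\kappa'(r))$. The integral of (2), with $s_r$ in place of $s$, is constant in $r$. Differentiating it once and twice gives
$$\mathbb E_rZ_r=0,\qquad\mathbb E_rZ_r^2=\kappa''(r)\,\mathbb E_r\lambda.$$
The first identity and (3) give $\kappa'(0)=0$. Since $Z_r$ has mean zero, (4) gives
$$\mathbb E_rZ_r^2\le\frac{|a|^2}\rho\,\mathbb E_r\lambda+\frac12\mathbb E_rZ_r^2.$$
Hence $\kappa''\le2|a|^2/\rho$, and so $\kappa(1)\le|a|^2/\rho$. It follows that $\tilde s\ge s_1>0$ on $K$ and $W(K,\tilde s)\le W(K,s_1)=W(K,s)$. ∎

### 2.3 Proof of Proposition 3(B)

Let $P=\Pr(u\in H)$. By (3), $\lambda\langle b,y-u\rangle$ has mean zero. It is a nonzero linear function of $z$, so Grünbaum's inequality gives
$$P\le1-1/e\le e^{-1/3}.\tag{5}$$

To use the depth $h$, put
$$\ell(u)=\langle b,y-u\rangle-h,\qquad Z=\lambda\ell(u),\qquad s_r=s-r\ell.$$
Note that $|\ell|\le6$ on $K$. Let $[0,r^*)$ be the set of $r\ge0$ for which $s_r>0$ on $K$. On this interval define
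$$\psi(r)=\log\mathbb E_0e^{rZ}=\log\frac{W(K,s_r)}{W(K,s)},\qquad m(r)=\mathbb E_r\lambda,\qquad m_0=m(0).$$
Then $\psi(0)=0$, $\psi'(0)=-hm_0$, $\psi''=\operatorname{Var}_rZ$ and $m'=\operatorname{Cov}_r(\lambda,Z)$.

Inequality (4) for the constant function $1$ reads $\operatorname{Var}_r\lambda\le\mathbb E_r\lambda^2/(2d)$. Hence
$$\mathbb E_r\lambda^2\le2m^2,\qquad\operatorname{Var}_r\lambda\le m^2/d.$$
Inequality (4) for $\ell$ then gives
$$\operatorname{Var}_rZ\le\Big(\frac1d+\frac{36}{2d}\Big)\mathbb E_r\lambda^2\le\frac{38m^2}d.$$
By Cauchy–Schwarz, $|m'|\le7m^2/d$, that is, $|(1/m)'|\le7/d$.

Let $r_0=d/(14m_0)$. For $r\le r_0$ with $r<r^*$ we get $m(r)\le2m_0$. Thus $\psi''(r)\le200m_0^2/d$, and
$$\psi(r)\le-rhm_0+100r^2m_0^2/d.\tag{6}$$
If $r^*\le r_0$, then (1) and Fatou's lemma would give $\psi(r)\to\infty$ as $r\uparrow r^*$, contradicting (6). So (6) holds on all of $[0,r_0]$.

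Take $r=hd/(200m_0)\le r_0$. Then
$$P=\Pr(Z\ge0)\le e^{\psi(r)}\le e^{-dh^2/400}.$$
Together with (5), this gives $1+dh^2\le403\log(1/P)$, which proves (B). ∎

## 3. The algorithm and the proof of Theorem 1

Put $\varepsilon_t=t^{-2}$. Use $\rho_t=\sqrt t$ for convex losses and $\rho_t=\mu t$ for $\mu$-strongly convex losses. In both cases $\rho_t$ is increasing and $\rho_t\le t$.

**Algorithm.** Start with $K_1=X+B$ and $s_1(u)=1/\rho_1+\rho_1|u|^2/2$. In round $t$:

1. Let $y_t=y(K_t,s_t)$. Play any $x_t\in X$ with $|x_t-y_t|\le2\varepsilon_t$, for example the point of $X$ nearest to $y_t$.
2. Observe $v_t=g_t(x_t)$ and subgradients $a_t$ of $f_t$ and $b_t$ of $g_t$ at $x_t$, with $|a_t|,|b_t|\le1$.
3. Set
$$s_{t+1}(u)=s_t(u)+\langle a_t,u-x_t\rangle+\frac{\rho_{t+1}-\rho_t}2|u-x_t|^2+\frac2{\rho_t}+3\varepsilon_t.$$
4. If $v_t>3\varepsilon_t$, call $t$ a *cut round* and set $H_t=\{u:\langle b_t,x_t-u\rangle\ge v_t-\varepsilon_t\}$. Otherwise set $H_t=\mathbb R^d$. Put
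$$K_{t+1}=K_t\cap H_t\cap(X+\varepsilon_{t+1}B).$$

The nearest point qualifies in item 1 because $y_t\in K_t\subseteq X+\varepsilon_tB$.

Fix $T$ and any $u^*\in S_T$. Let $\mathcal C$ be the set of cut rounds up to $T$. For $t\in\mathcal C$ put $h_t=v_t-3\varepsilon_t$.

**Step 1: a ball around $u^*$ survives.** Convexity and $g_t(u^*)\le0$ give
$$v_t\le\langle b_t,x_t-u^*\rangle\le2.$$
Hence $u^*+\varepsilon_tB\subseteq H_t$, and therefore
$$u^*+\varepsilon_tB\subseteq K_t\subseteq2B\qquad(t\le T+1).\tag{7}$$
In a cut round we also have $b_t\ne0$ and $0<h_t\le2$. Since $|x_t-y_t|\le2\varepsilon_t$,
$$H_t\subseteq\{u:\langle b_t,y_t-u\rangle\ge h_t\}.\tag{8}$$

**Step 2: the potential decreases.** The pair $(K_1,s_1)$ is $\rho_1$-admissible. Suppose $(K_t,s_t)$ is $\rho_t$-admissible, and write $W_t=W(K_t,s_t)$. By Proposition 3(A) with $a=2a_t$, the function
$$\tilde s_t(u)=s_t(u)+2\langle a_t,u-y_t\rangle+4|a_t|^2/\rho_t$$
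is positive on $K_t$, and $W(K_t,\tilde s_t)\le W_t$. On $K_t$ we have
$$s_{t+1}\ge\tfrac12(s_t+\tilde s_t)+\varepsilon_t\ge\sqrt{s_t\tilde s_t}>0.$$
Together with (7), this shows that $(K_{t+1},s_{t+1})$ is $\rho_{t+1}$-admissible. So the algorithm is well defined.

By Cauchy–Schwarz,
$$W_{t+1}\le\sqrt{W(K_t\cap H_t,s_t)\,W(K_t,\tilde s_t)}.$$
Thus $W_{t+1}\le W_t$ in every round. In cut rounds, (8) and Proposition 3(B) give
$$W_{t+1}\le e^{-(1+dh_t^2)/1000}\,W_t.\tag{9}$$

**Step 3: regret.** We have $s_{T+1}(u^*)>0$ and $\sum_t3\varepsilon_t<5$. Therefore
$$\sum_{t=1}^T\Big(\langle a_t,x_t-u^*\rangle-\frac{\rho_{t+1}-\rho_t}2|u^*-x_t|^2\Big)\le\frac1{\rho_1}+\frac{\rho_1}2+\sum_{t=1}^T\frac2{\rho_t}+5.\tag{10}$$

For $\rho_t=\sqrt t$, convexity and $|u^*-x_t|\le2$ give $\mathrm{Reg}_T\le6\sqrt T+6.5$. This is at most $8\sqrt T$ when $T\ge16$. For $T<16$, use $\mathrm{Reg}_T\le2T\le8\sqrt T$.

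For $\rho_t=\mu t$, strong convexity makes each summand on the left of (10) at least $f_t(x_t)-f_t(u^*)$. The right side is at most $(9+2\log T)/\mu$.

**Step 4: the potential cannot fall far.** Since $s_1\ge1/\rho_1$,
$$W_1\le2^d\rho_1^n\operatorname{vol}B.$$
On $2B$ we have $|u-x_t|\le3$, so
$$s_{T+1}\le\frac1{\rho_1}+2\rho_1+3T+\frac92(\rho_{T+1}-\rho_1)+\frac{2T}{\rho_1}+5\le\frac{11(T+1)}{\rho_1}.$$
Integrating over the ball in (7) gives
$$W_{T+1}\ge(T+1)^{-2d}e^{-4d}\Big(\frac{\rho_1}{11(T+1)}\Big)^n\operatorname{vol}B.$$
Hence
$$\log(W_1/W_{T+1})\le d(\log2+4+20\log11+22L)\le100dL.$$
Combining this with (9) yields the main estimate:
$$\boxed{\ \sum_{t\in\mathcal C}(1+dh_t^2)\le10^5\,dL.\ }\tag{11}$$

**Step 5: violation.** By (11), $|\mathcal C|\le10^5dL$ and $\sum_{t\in\mathcal C}h_t^2\le10^5L$. The first inequality is the claimed bound on the number of exceptional rounds. Also,
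$$\mathrm{CCV}_T\le5+\sum_{t\in\mathcal C}h_t\le5+\sqrt{10^5L\,|\mathcal C|}.$$
Since $|\mathcal C|\le\min\{10^5dL,T\}$, this gives the bounds $C\sqrt d\,L$ and $C\sqrt{TL}$.

The remaining bound follows from a cap-packing argument, of the kind used in polytope approximation.

**Lemma 5.** Let $y_1,\dots,y_N\in2B$, let $e_1,\dots,e_N$ be unit vectors, and let $h_i\in(0,2]$. If $\langle e_i,y_i-y_j\rangle\ge h_i$ whenever $i<j$, then $\sum_ih_i\le18N^{\alpha_d}$.

*Proof.* Consider the caps
$$A_i=\{x\in y_i+B:\langle e_i,x-y_i\rangle>1-h_i\}\subseteq3B.$$
If $j>i$ and $x\in y_j+B$, then $\langle e_i,x-y_i\rangle\le1-h_i$. So the caps are pairwise disjoint.

Put $\theta=h_i/2\le1$. The cap $A_i$ contains the ellipsoid
$$\{y_i+(1-\theta+\theta p)e_i+\sqrt\theta\,q:\ p\in\mathbb R,\ q\perp e_i,\ p^2+|q|^2<1\},$$
because $p>-1$ and
$$(1-\theta+\theta p)^2+\theta|q|^2\le1-\theta+\theta(p^2+|q|^2)\le1.$$
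This ellipsoid has volume $\theta^{(d+1)/2}\operatorname{vol}B$. Hence $\sum_i(h_i/2)^{(d+1)/2}\le3^d$. Hölder's inequality gives $\sum_ih_i\le2\cdot3^{2d/(d+1)}N^{\alpha_d}\le18N^{\alpha_d}$. ∎

If $t\in\mathcal C$ and $t'>t$, then $y_{t'}\in H_t$. By (8), Lemma 5 applies to the cut rounds with $e_t=b_t/|b_t|$. Thus
$$\mathrm{CCV}_T\le5+18(10^5dL)^{\alpha_d}.$$
This completes the proof of Theorem 1. ∎

## 4. Lower bounds

The adversary draws the learner toward a target point, cuts that target off, and moves on to a nearby target. Each phase may last a constant factor longer than the previous one, which overcomes any negative regret the learner has saved.

Three related constructions precede ours. Layered spherical packings were used against one specific algorithm in [12]. Geometrically growing deadlines were used to bound movement in a related model in [11]. Revealing a vertex of a cube one coordinate at a time goes back to [17].

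It suffices to treat deterministic learners. Replace a randomized learner by its mean action given the past functions. On each fixed sequence, Jensen's inequality shows that this increases neither expected regret nor expected violation. Against a deterministic learner, an adaptive adversary produces a fixed sequence.

### 4.1 The targets

**Lemma 6.** Let $m\ge2$, $M\ge1$ and $\gamma=\frac18(M+1)^{-2/(m+1)}$. There are unit vectors $e_1,\dots,e_{M+1}\in\mathbb R^m$ and points $p_1,\dots,p_{M+1}$ of norm at most $\frac12$ such that, for all $i<j$,
$$\langle e_i,p_i-p_j\rangle\ge\gamma,\qquad\langle e_i,p_i-p_j\rangle+|p_i-p_j|^2\le160\gamma(j-i)^2.\tag{12}$$

*Proof.* Let $\delta=(M+1)^{-1/(m+1)}$, so that $\gamma=\delta^2/8$. Take a maximal $\delta$-separated subset $E$ of the unit sphere. The open $\delta$-balls around $E$ cover the sphere. Projecting onto a hyperplane and comparing volumes gives $|E|\ge\delta^{-(m-1)}$.

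The sphere is connected, so the graph joining points of $E$ at distance at most $2\delta$ is connected. The vertices of any finite connected graph can be ordered so that consecutive ones are at graph distance at most $3$ [18]. So we can order $E$ with consecutive points at Euclidean distance at most $6\delta$.

For $l=0,1,\dots,\lfloor\delta^{-2}\rfloor$, list the points $(\frac12-l\delta^2/4)e$ with $e\in E$, traversing $E$ alternately forwards and backwards. The list has at least $\delta^{-(m+1)}=M+1$ entries. Write the first $M+1$ of them as $p_j=r_je_j$, with $r_j\in[\frac14,\frac12]$.

For $i<j$,
$$\langle e_i,p_i-p_j\rangle=(r_i-r_j)+\tfrac12r_j|e_i-e_j|^2.$$
Both terms are nonnegative, and either $r_i-r_j\ge\delta^2/4$ or $|e_i-e_j|\ge\delta$. This gives the first inequality in (12).

Also, $r_i-r_j\le(j-i)\delta^2/4$ and $|e_i-e_j|\le6\delta(j-i)$. So the inner product is at most $9.25\,\delta^2(j-i)^2$, and $|p_i-p_j|\le3.25\,\delta(j-i)$. Since $9.25+3.25^2<20$, the second inequality follows. ∎

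### 4.2 The adversary

**Proposition 7.** Let $d=m+k$ with $m\ge2$ and $k\ge0$, and let $X=B$. Suppose $R\ge1$ and the integer $M\ge1$ satisfy
$$10^{6M}R\le T,\qquad2(k+1)M\le T.$$
Every learner that guarantees $\mathrm{Reg}_T\le R$ can be forced to incur
$$\mathrm{CCV}_T\ge2^{-8}\sqrt{k+1}\;M^{1-2/(m+1)}.$$
If also $(k+1)M\le R$, the same holds when all losses are required to be $\frac12$-strongly convex.

*Proof.* Write $x=(x',x'')\in\mathbb R^m\times\mathbb R^k$, and take $\gamma,e_j,p_j$ from Lemma 6. Note that $\gamma\ge M^{-2/(m+1)}/16$. Define
$$D_j(x)=\langle e_j,p_j-x'\rangle,\qquad\phi_j(x)=\tfrac14\big(D_j(x)+|x-(p_j,0)|^2\big).$$
Each $\phi_j$ is $\frac12$-strongly convex, with gradient of norm at most $1$ on $B$.

If $k\ge1$, let $\beta=\gamma/(4\sqrt k)$ and $Q=[-\beta,\beta]^k$. If $k=0$, let $\beta=0$ and $Q=\{0\}$. Every $q\in Q$ has $|q|\le\gamma/4$, so $\{p_j\}\times Q\subseteq B$. Set the deadlines
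$$T_j=4000^j\lceil R/\gamma\rceil.$$

The adversary runs phases $j=1,\dots,M$. In phase $j$ it answers $x_t$ as follows.

- **Far round: $D_j(x_t)\ge\gamma/4$.** It uses $f_t=\phi_j$ and $g_t=0$.
- **Near round: $D_j(x_t)<\gamma/4$.** It uses $f_t=0$. Suppose this is the $l$-th near round of the phase.
  - If $l\le k$, it picks a sign $\sigma_l$ with $\sigma_l(x_t'')_l\le0$ and uses
  $$g_t(x)=\tfrac12\big(\beta-2\beta D_j(x)/\gamma-\sigma_lx''_l\big).$$
  Then $g_t(x_t)\ge\beta/4$.
  - If $l=k+1$, it uses $g_t(x)=\gamma-D_j(x)$ and ends the phase. Then $g_t(x_t)\ge3\gamma/4$.

All these constraints are affine and $1$-Lipschitz.

*Feasibility.* For $i<j$, (12) gives $D_i\ge\gamma$ on $\{p_j\}\times Q$. So this set satisfies every constraint of phase $i$. While phase $j$ is unfinished, let $q_l=\sigma_l\beta$ for the signs already chosen in that phase, and let $q_l=0$ otherwise. Then $u=(p_j,q)$ satisfies all constraints issued so far.

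*Stopping.* If phase $j$ reaches $T_j$ far rounds, the adversary stops with this point $u$. If all $M$ phases finish, it stops with $u=(p_{M+1},0)$. After stopping it uses $g_t=0$ and $f_t(x)=\frac14|x-u|^2$. Thus $u\in S_T$, and the rounds after stopping contribute nonnegative regret against $u$.

The adversary stops by round $T$. There are at most $(k+1)M\le T/2$ near rounds. Since $\lceil R/\gamma\rceil\le17MR$, the number of far rounds is at most
$$\sum_{j=1}^MT_j\le34MR\cdot4000^M\le\tfrac12\,10^{6M}R\le T/2.$$

*No deadline is reached.* Suppose phase $j$ reaches its deadline, and consider the regret against $u=(p_j,q)$. Each far round of phase $j$ contributes at least
$$\tfrac14(\gamma/4-|q|^2)\ge\gamma/32.$$
By (12), each far round of a phase $i<j$ contributes at least
$$\tfrac14\big(\gamma/4-160\gamma(j-i)^2-|q|^2\big)\ge-40\gamma(j-i)^2.$$
Near rounds contribute zero. Hence
$$\mathrm{Reg}_T\ge\gamma T_j\Big(\frac1{32}-40\sum_{l\ge1}l^2\,4000^{-l}\Big)\ge\frac{\gamma T_j}{64}\ge62R,\tag{13}$$
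a contradiction.

So all $M$ phases finish, and
$$\mathrm{CCV}_T\ge M\Big(\frac{k\beta}4+\frac{3\gamma}4\Big)\ge\frac{M\gamma\sqrt{k+1}}{16}\ge2^{-8}\sqrt{k+1}\,M^{1-2/(m+1)}.$$

For the strongly convex version, use $f_t=\phi_j$ in near rounds too. This lowers the bound (13) by at most $2(k+1)M\le2R$, so the contradiction persists. ∎

### 4.3 The lower bounds in Theorem 2

On $X=B$, violation $1$ can always be forced in the first round. Choose a unit vector $e$ with $\langle e,x_1\rangle\le0$, use $g_1(x)=1-\langle e,x\rangle$, and use $g_t=0$ afterwards. This covers $d=1$ and every case below in which $M=0$, since the claimed bounds are then constants.

**(a)** Apply Proposition 7 with $k=0$ and $M=\lfloor\log(T/R)/\log10^6\rfloor$.

**(b)** It suffices to treat $R=T^{0.99}$. Define $M$ as in (a). If $M\ge1$, then $c\log T\le M\le\log T$ and $d\ge\log\log T\ge2$. Choose $k$ by
$$k+1=\min\{\lfloor d/2\rfloor,\lfloor T/(2M)\rfloor\}.$$
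Then $m=d-k\ge d/2+1$. Since $\log M\le d$, we have $M^{2/(m+1)}\le e^4$. Proposition 7 gives violation at least $cM\sqrt{\min\{d,T/M\}}$, as claimed.

**(c)** Use the same two choices of $k$, with $R=T^{0.99}$. In both cases $k+1\le T^{0.9}$ and $M\le T^{0.01}$. So $(k+1)M\le R$, and the strongly convex version of Proposition 7 applies. ∎

## 5. The upper bounds in Theorem 2

The upper bound in (b) is contained in Theorem 1. For (a), we must replace $\log T$ by $\log(2dT/R)$. We do this by running the algorithm of Theorem 1 on blocks of rounds. In this section the learner uses the revealed sets $S_t$.

We use the following property of the Steiner point [19]. It assigns to each nonempty compact convex set $A\subset\mathbb R^d$ a point $\mathrm{st}(A)\in A$. If $A_1\supseteq A_2\supseteq\cdots$ lie in a ball of radius $\delta$, then
$$\sum_i|\mathrm{st}(A_{i+1})-\mathrm{st}(A_i)|\le d\delta.\tag{14}$$

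Let $J=\lceil(C_1dT/R)^2\rceil$ for a large universal constant $C_1$. If $J\ge T$, Theorem 1 already gives the claim. Otherwise put
$$\nu=\lceil2T/J\rceil\le3T/J,\qquad\delta=1/(dJ).$$

At the start of block $j$, the algorithm of Theorem 1 proposes a point $\bar x_j$. In each round $t$ of the block we play
$$x_t=\mathrm{st}\big(S_{t-1}\cap(\bar x_j+\delta B)\big).$$
The block ends after $\nu$ rounds, when this intersection is empty, or when the game ends. A block may contain no rounds. We then give the algorithm the functions
$$\bar f_j=\frac1\nu\sum_{t\in\text{block }j}f_t,\qquad\bar g_j=\operatorname{dist}(\cdot,S),$$
where $S$ is the current feasible set. Both satisfy the assumptions of Theorem 1, and $\bar g_j$ vanishes on $S_T$.

*There are at most $J$ blocks.* A block that ends with an empty intersection has $\bar g_j(\bar x_j)>\delta$. For such a block, either $3/j^2>\delta$ or $\bar g_j(\bar x_j)>3/j^2$. By Theorem 1, the number of such blocks among the first $J$ is at most
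$$\sqrt{3dJ}+Cd\log(J+1).$$
Since $d\le\sqrt J/C_1$, this is at most $J/2$ for large $C_1$. If the game had not ended after $J$ blocks, at least $J/2$ of them would be full. These would contain at least $T$ rounds, a contradiction.

*Regret.* Since $|x_t-\bar x_j|\le\delta$ within block $j$,
$$\mathrm{Reg}_T\le\delta T+8\nu\sqrt J\le25T/\sqrt J\le R.$$

*Violation.* If rounds $t$ and $t+1$ are in the same block, then $x_{t+1}\in S_t$, so $g_t(x_t)\le|x_t-x_{t+1}|$. In the last round of block $j$,
$$g_t(x_t)\le\operatorname{dist}(x_t,S_t)\le\delta+\bar g_j(\bar x_j).$$
By (14) and Theorem 1,
$$\mathrm{CCV}_T\le J(d+1)\delta+\sum_j\bar g_j(\bar x_j)\le2+C\big(d\log(J+1)\big)^{\alpha_d}.$$
Finally, $\log(J+1)\le C\log(2dT/R)$. This completes the proof of Theorem 2. ∎

## 6. Remarks

**Why projected gradient descent cannot reach these rates.** Our algorithm saves negative regret and later spends it to stay away from the boundary. Some such behavior is necessary.

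Let $d\ge2$, and suppose a learner on $B$ has regret at most $R\ge1$ on *every interval* of rounds, against every $u\in S_T$. Run the adversary of Section 4 with $k=0$ and all deadlines equal to $\lceil33R/\gamma\rceil$. Reaching a deadline would give regret above $R$ within that phase alone. So $M$ phases finish within $CRM^{(d+3)/(d+1)}$ rounds, and the violation is at least $cM^{\alpha_d}$. Taking $M$ as large as possible gives
$$\mathrm{CCV}_T\ge c\,(T/R)^{(d-1)/(d+3)}.$$
Every method with $O(\sqrt T)$ regret on all intervals therefore has polynomial violation. This includes gradient descent projected onto $S_t$.

**Computation.** The algorithm of Theorem 1 needs $y_t$ only to accuracy $t^{-2}$. By (3), $y_t$ is a ratio of coordinates of the mean of an explicit log-concave density on $\mathbb R^{d+1}$. It can therefore be approximated by log-concave sampling [16]. Our theorems make no claim about running time. Whether these rates can be achieved at a cost per round close to that of gradient descent is open.

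**The remaining gap.** Our bounds match in every fixed dimension for all $8\sqrt T\le R\le T$. For $R\le T^{0.99}$, they match up to universal constants whenever $d\ge\log\log T$. For such $R$ and smaller $d$, Theorem 1 and Theorem 2(a) differ by a factor $O(d)$, which is at most $O(\log\log T)$.

## References

1. H. Yu, M. J. Neely, X. Wei. Online convex optimization with stochastic constraints. NeurIPS 2017; arXiv:1708.03741.
2. M. J. Neely, H. Yu. Online convex optimization with time-varying constraints. arXiv:1702.04783, 2017.
3. S. Mannor, J. N. Tsitsiklis, J. Y. Yu. Online learning with sample path constraints. JMLR 10, 2009.
4. K. Yu, J. Lee, D. Lee. Constrained online convex optimization without Slater's condition. arXiv:2606.31480, 2026.
5. V. Aggarwal. Constrained online learning with noisy constraint values. arXiv:2609.06921, 2026.
6. A. Sinha, R. Vaze. Optimal algorithms for online convex optimization with adversarial constraints. NeurIPS 2024.
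7. A. Sinha, R. Vaze. Beyond $\tilde O(\sqrt T)$ constraint violation for online convex optimization with adversarial constraints. 2025.
8. R. Vaze, A. Sinha. $O(\sqrt T)$ static regret and instance dependent constraint violation for constrained online convex optimization. 2025.
9. H. Balasundaram, K. K. Mahendran, R. Vaze. Breaking the $O(\sqrt T)$ cumulative constraint violation barrier while achieving $O(\sqrt T)$ static regret in constrained online convex optimization. arXiv:2603.20671, 2026.
10. D. Sarkar, A. Sinha. Improved guarantees for constrained online convex optimization via self-contraction. Preprint, 2026.
11. D. Sarkar, A. Chakrabartty. Nested convex-body chasing for online optimization with evolving feasible sets. arXiv:2608.29074, 2026.
12. H. Balasundaram, K. K. Mahendran, R. Vaze. Lower bound on the cumulative constraint violation for the OGD+Projection algorithm for constrained online convex optimization. arXiv:2607.10808, 2026.
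13. W. M. Koolen, T. van Erven. Second-order quantile methods for experts and combinatorial games. COLT 2015. T. van Erven, W. M. Koolen. MetaGrad: multiple learning rates in online learning. NeurIPS 2016.
14. H. J. Brascamp, E. H. Lieb. On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. J. Funct. Anal. 22, 1976.
15. S. G. Bobkov, M. Ledoux. From Brunn–Minkowski to Brascamp–Lieb and to logarithmic Sobolev inequalities. Geom. Funct. Anal. 10, 2000.
16. L. Lovász, S. Vempala. The geometry of logconcave functions and sampling algorithms. Random Structures & Algorithms 30, 2007.
17. J. Friedman, N. Linial. On convex body chasing. Discrete Comput. Geom. 9, 1993.
18. J. J. Karaganis. On the cube of a graph. Canad. Math. Bull. 11, 1968. The result is also due to M. Sekanina (1960).
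19. S. Bubeck, B. Klartag, Y. T. Lee, Y. Li, M. Sellke. Chasing nested convex bodies nearly optimally. SODA 2020.
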